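\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{theo}{{\sc Theorem}}
\newtheorem{lem}[theo]{{\sc Lemma}}
\newtheorem{prop}[theo]{{\sc Proposition}}
\newenvironment{rem}{\medskip\noindent{\it Remark:\/} }{\medskip}

\newcommand{\R}{{\mathbb R}}
\newcommand{\Fix}{\mathrm{Fix}(\sigma)}
\newcommand{\inj}{\mathrm{inj}(M)}
\newcommand{\kcal}{\mathcal{K}}

\begin{document}
\title[A short proof of the logarithmic lower bound]
{A short proof of the logarithmic lower bound for nodal domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Zelditch proved that on a negatively curved real Riemann surface, almost all
even or odd eigenfunctions have at least $C(\log\lambda)^K$ nodal domains,
for $K<\frac16$. We give a short proof, with $K=1$, which needs neither small
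scale quantum ergodicity nor a Kuznecov formula. It applies the qualitative
restriction theorem for Cauchy data to one fixed symbol for each parity, and
takes the rate from B\'erard's sup norm estimate. A supplementary section
shows that one further lemma raises the bound to $C\lambda^{1/4}$.
\end{abstract}
\maketitle

\section{Introduction}

Ghosh, Reznikov and Sarnak \cite{GRS} showed that nodal domains of an
eigenfunction with a reflection symmetry can be counted through its zeros on
the fixed curve. Jung and Zelditch \cite{JZ} used this to prove that, on
negatively curved surfaces with a reflection, the number of nodal domains tends
to infinity along a density one subsequence. Zelditch \cite{Z} then obtained a
logarithmic rate, by producing a zero in each of a family of shrinking arcs.
His proof rests on the logarithmic scale quantum ergodicity of
Hezari--Rivi\`ere \cite{HeR} and Han \cite{H}, and it is the only earlier proof
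known to us. The purpose of this note is to obtain the rate on one fixed arc.

The method comes from a parallel line of work. Jang and Jung \cite{JJ} detected
sign changes from the fact that the limiting frequency distribution along the
curve is not positive definite. Jung and Young \cite{JY} counted sign changes
of Eisenstein series by correlating values about a wavelength apart. The
closest work is that of Zenz \cite{Zenz}, on even Hecke--Maass forms of the
modular surface. He proves by arithmetic methods that the correlation at the
shift $3\pi/2$ is negative, and converts this into a count of zeros with a sup
norm bound. That shift, and the counting step of \S\ref{CONCLUSION}, are his.
What we add is that in the setting of \cite{Z} the negative correlation
follows in a few lines from \cite{CTZ}, for both parities, and that B\'erard's
estimate then suffices.

Let $(M,J,\sigma)$ be a compact Riemann surface of genus $\mathfrak g\ge2$ with
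an anti-holomorphic involution such that $\Fix\ne\emptyset$. Let $g$ be a
$\sigma$-invariant $C^\infty$ metric of negative curvature, so that $\Fix$ is a
finite disjoint union of simple closed geodesics. Eigenfunctions
$\Delta u=-\lambda u$ are real and $L^2$-normalized. We call $u$ even or odd
if $u\circ\sigma=u$ or $u\circ\sigma=-u$. We write $Z_u$ for its zero set and
$N(u)$ for the number of components of $M\setminus Z_u$.

\begin{theorem}\label{theo1}
There is a constant $C_g>0$ with the following property. Let $\{u_j\}$ be any
orthonormal eigenbasis of $L^2_{even}(M)$ or of $L^2_{odd}(M)$, ordered by
eigenvalue. Then there is a set $A\subset\mathbb N$ of density one such that
$$N(u_j)\ge C_g\log\lambda_j,\qquad j\in A.$$
\end{theorem}

This contains Theorem 1.1 of \cite{Z}, in which the right side is
$C_g(\log\lambda_j)^K$ with $K<\frac16$. The proof occupies
\S\S\ref{CORRSECT}--\ref{CONCLUSION}.

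\begin{rem}
The logarithm is not the limit of the method. In \S\ref{POWERSECT}, which is
not needed for Theorem \ref{theo1}, we add one lemma on the wave kernel for
bounded times and obtain the following.
\end{rem}

\begin{theorem}\label{theo2}
Theorem \ref{theo1} holds with $\lambda_j^{1/4}$ in place of $\log\lambda_j$.
\end{theorem}

\subsection{Notation for Cauchy data and correlations}

Put $h=\lambda^{-1/2}$. Fix a component $\gamma$ of $\Fix$, with arclength
parameter $s$ and unit normal $\nu$. Symmetry forces one half of the Cauchy
data of $u$ on $\gamma$ to vanish. The other half is
$$f(s)=u(\gamma(s))\quad(u\text{ even}),\qquad
  f(s)=h\,\partial_\nu u(\gamma(s))\quad(u\text{ odd}).$$
Fix an open arc $\beta\subset\gamma$ of length less than half the injectivity
radius $\inj$, and identify it with its parameter interval. Fix a non-zero
$\chi\in C_0^\infty(\beta)$ with $0\le\chi\le1$. For real even
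$\kappa\in C_0^\infty(\R)$, define the correlation
\begin{equation}\label{Q}
Q_\kappa(f)=\iint\chi(s)\,\kappa(t)\,
f\big(s+\tfrac{ht}2\big)f\big(s-\tfrac{ht}2\big)\,dt\,ds .
\end{equation}
The letters $c,C$ denote positive constants independent of the eigenfunction
and of the basis. The Fourier transform is
$\hat\kappa(\xi)=\int e^{-it\xi}\kappa(t)\,dt$.

\subsection{Main steps of the proof}

There are three ingredients. The first says that, at a suitable separation,
the values of $f$ tend to have opposite signs.

\begin{prop}\label{CORR}
There are an even function $\kappa\ge0$ in $C_0^\infty(-6,6)$ and $c>0$ such
that, for any basis as in Theorem \ref{theo1}, $Q_\kappa(f)\le-c$ along a
subsequence of density one.
\end{prop}

The second is the topological inequality of \cite{GRS,JZ}. We include a proof,
since $\Fix$ is assumed in \cite{JZ} to separate $M$.

\begin{prop}\label{EULER}
For any even or odd eigenfunction, the number $n$ of zeros of $f$ in $\beta$
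is finite, and $N(u)\ge\frac n2+1-\mathfrak g$.
\end{prop}

The third, also used in \cite{JZ,Z}, is B\'erard's estimate \cite{Be} (see also
\cite{So}): on a compact surface of non-positive curvature,
$\|u\|_\infty^2\le C\lambda^{1/2}/\log\lambda$ for $\lambda\ge2$. Interior
elliptic estimates on balls of radius $h$ give
$\|h\nabla u\|_\infty\le C\|u\|_\infty$. So for both parities,
\begin{equation}\label{SUP}
h\,\|f\|_\infty^2\le\frac C{\log\lambda}.
\end{equation}

The integrand in \eqref{Q} can be negative only within $3h$ of a zero of $f$.
By \eqref{SUP}, each zero then accounts for at most $C/\log\lambda$ of the
negative correlation, so there are at least $c\log\lambda$ zeros. The argument
never has to locate them. For this reason it needs no shrinking arcs, variance
estimates, period bounds or uniformity over a cover.

\section{Proof of Proposition \ref{CORR}}\label{CORRSECT}

\subsection{Review of quantum ergodic restriction}

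A sequence of eigenfunctions with $h\to0$ is QE (quantum ergodic) if
$\langle Op_h(a)u,u\rangle$ tends to the Liouville average of $a$ over $S^*M$,
for every symbol $a$ of order zero. The geodesic flow of $g$ is ergodic. By the
theorem of Shnirelman, Zelditch and Colin de Verdi\`ere
\cite[Chapter 15]{Zw}, every orthonormal eigenbasis of $L^2(M)$ therefore has
a QE subsequence of density one.

The same is true of an even or odd basis $\{u_j\}$. Indeed, take a disc $D$
disjoint from $\sigma(D)$, and extend functions in $H_0^1(D)$ evenly or oddly.
By min-max, $\lambda_j$ is at most the $j$th Dirichlet eigenvalue of $D$, which
is $O(j)$. Complete $\{u_j\}$ to an ordered eigenbasis of $L^2(M)$. By Weyl's
law $u_j$ has index $O(j)$ in it, so an exceptional set of density zero in the
full basis has density zero in $\{u_j\}$.

We use the following theorem of Christianson, Toth and Zelditch, a consequence
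of the Rellich identity. It concerns a fixed symbol and gives no rate.

\begin{theo}[{\cite[Theorem 1]{CTZ}}]\label{QER}
Let $H\subset M$ be a smooth simple closed curve which separates $M$, with
arclength $s$. Let $a(s,\xi)$ be a symbol of order zero on $T^*H$, and $a^w$ its
semi-classical Weyl quantization. Along any QE sequence,
\begin{multline*}
\langle a^w h\partial_\nu u,h\partial_\nu u\rangle_{L^2(H)}
+\langle a^w(1+h^2\partial_s^2)u,u\rangle_{L^2(H)}\\
\longrightarrow\ \frac4{\mathrm{vol}(S^*M)}
\int_H\int_{-1}^1a(s,\xi)(1-\xi^2)^{1/2}\,d\xi\,ds .
\end{multline*}
\end{theo}

\subsection{The limit of the correlation}

Let $B(t)=J_0(t)$ in the even case and $B(t)=J_1(t)/t$ in the odd case.
Poisson's integral for the Bessel functions reads
\begin{equation}\label{POISSON}
\pi B(t)=\int_{-1}^1e^{-it\xi}(1-\xi^2)^{\mp1/2}\,d\xi ,
\end{equation}
with the upper sign in the even case.

\begin{lem}\label{LIMIT}
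Let $\kappa=k+k''$, where $k\in C_0^\infty(\R)$ is real and even. Along any QE
sequence of fixed parity,
$$Q_\kappa(f)\to c_0\int\kappa(t)B(t)\,dt,\qquad
c_0=\frac{4\pi}{\mathrm{vol}(S^*M)}\int\chi\,ds>0.$$
\end{lem}

\begin{proof}
Extend $\beta$ to a smooth closed curve $H$ bounding a disc. In the arclength
coordinate, the Weyl quantization of $\chi(s)\hat\kappa(\xi)$ has kernel
$$h^{-1}\chi\Big(\frac{s+s'}2\Big)\,\kappa\Big(\frac{s-s'}h\Big).$$
For small $h$ this is supported in $\beta\times\beta$, and
$Q_\kappa(f)=\langle(\chi\hat\kappa)^wf,f\rangle$.

If $u$ is odd, then $u=0$ on $\beta$, and the claim is Theorem \ref{QER} for
$a=\chi\hat\kappa$ together with \eqref{POISSON}.

If $u$ is even, then $\partial_\nu u=0$ on $\beta$, and we take
$a=\chi\hat k$. After two integrations by parts, the kernel of
$a^w(1+h^2\partial_s^2)$ is
$$h^{-1}\Big(\chi\,(k+k'')-h\,\chi'k'+\tfrac{h^2}4\chi''k\Big),$$
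with the same arguments as above. By \eqref{SUP},
$$\langle a^w(1+h^2\partial_s^2)f,f\rangle
=Q_\kappa(f)+O(h\|f\|_\infty^2)=Q_\kappa(f)+o(1).$$
Since $\hat k\,(1-\xi^2)^{1/2}=\hat\kappa\,(1-\xi^2)^{-1/2}$, the claim again
follows from Theorem \ref{QER} and \eqref{POISSON}.
\end{proof}

\subsection{Completion of the proof of Proposition \ref{CORR}}

Let $k_0(t)=-\cos t$ for $|t|\le3\pi/2$, and $k_0(t)=0$ otherwise. This function
is continuous, and its derivative jumps by $+1$ at each of $\pm3\pi/2$. Hence
$$k_0+k_0''=\delta_{3\pi/2}+\delta_{-3\pi/2}.$$
Take an even $\eta\ge0$ in $C_0^\infty(-\frac12,\frac12)$ with $\int\eta=\frac12$,
and put $k=k_0*\eta$. Then
$$\kappa=k+k''=\eta(\,\cdot-3\pi/2)+\eta(\,\cdot+3\pi/2)$$
is non-negative, has integral $1$, and is supported in $4<|t|<5.5$. The first
two positive zeros of $J_0$ are $2.40\ldots$ and $5.52\ldots$, and those of
$J_1$ are $3.83\ldots$ and $7.01\ldots$. Thus $B<0$ on the support of $\kappa$
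for both parities, and the limit in Lemma \ref{LIMIT} is negative. Take $-c$ to
be half of this limit, and discard finitely many terms of the QE subsequence.
\qed

\section{Proof of Proposition \ref{EULER}}

We use the local structure of nodal sets on a surface \cite[\S2]{Ch}. At a
zero, $u$ vanishes to a finite order $q$, and its leading Taylor polynomial in
normal coordinates is harmonic. Nearby, $Z_u$ consists of $2q$ arcs issuing
from that point. Only finitely many zeros have $q\ge2$.

Let $\Gamma=Z_u\cup\Fix$. If $u$ is odd, then $\Gamma=Z_u$, and the zeros of
$f$ are points with $q\ge2$. If $u$ is even, take normal coordinates $(s,y)$ at
a zero on $\Fix$, with $\sigma(s,y)=(s,-y)$. The leading polynomial is even in
$y$, hence a multiple of $\mathrm{Re}\,(s+iy)^q$, so the zero is isolated in
$\Fix$. In both cases $\Gamma$ is a finite graph, once a vertex is placed on
each component which is a circle. Every vertex has degree at least $2$, and
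every zero of $f$ is a vertex of degree at least $4$.

Let $n_0,n_1,n_2$ be the numbers of vertices, edges and faces, a face being a
component of $M\setminus\Gamma$. Summing degrees gives $n_1-n_0\ge n$. Each face
has Euler characteristic at most $1$, so $n_0-n_1+n_2\ge2-2\mathfrak g$.
Therefore
$$n_2\ge n+2-2\mathfrak g .$$

It remains to see that a nodal domain contains at most two faces. Let $U$ be a
face, and $W$ the closure of $U\cup\sigma(U)$. We claim that $W\setminus Z_u$ is
open. A point of this set which is not on $\Fix$ lies in $U$ or $\sigma(U)$.
Around a point which is on $\Fix$, take a small disc missing $Z_u$. It is cut by
$\Fix$ into two halves, exchanged by $\sigma$. One half meets $U\cup\sigma(U)$,
so the whole disc lies in $W$. Thus $W\setminus Z_u$ is open and closed in
$M\setminus Z_u$. The nodal domain containing $U$ therefore contains no face
other than $U$ and possibly $\sigma(U)$. Hence $N(u)\ge n_2/2$. \qed

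\section{Conclusion of proof}\label{CONCLUSION}

Let $u$ belong to the subsequence of Proposition \ref{CORR}, with $h$ so small
that the $3h$-neighborhood of $\operatorname{supp}\chi$ lies in $\beta$.
Suppose that the integrand of \eqref{Q} is negative at $(s,t)$. Then $|t|<6$, and
$f$ has opposite signs at $s\pm ht/2$. So $s$ is within $3h$ of one of the $n$
zeros of $f$ in $\beta$. Such $s$ form a set of measure at most $6nh$. As
$\int\kappa=1$, the estimate \eqref{SUP} gives
$$c\le-Q_\kappa(f)\le6nh\,\|f\|_\infty^2\le\frac{Cn}{\log\lambda}.$$
By Proposition \ref{EULER}, $N(u)\ge\frac c{2C}\log\lambda+1-\mathfrak g$.
Discarding finitely many more terms proves Theorem \ref{theo1}. \qed

\section{Proof of Theorem \ref{theo2}}\label{POWERSECT}

The last estimate allowed $f$ to be as large as \eqref{SUP} permits near every
zero at once. We now bound the mass near all the zeros together. The argument
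is analogous to that of Brooks and Lindenstrauss \cite{BL} for eigenvectors of
regular graphs. The splitting of a spectral kernel into a local and a global
part is familiar from \cite{Be,Chen}.

\subsection{The smoothed spectral kernel on $\gamma$}

Let $\rho$ be an even Schwartz function with $\hat\rho\in C_0^\infty(\R)$. Put
$\mu=1/h$ and $p(\tau)=\rho(\tau-\mu)+\rho(\tau+\mu)$, and let $P(x,y)$ be the
kernel of $p(\sqrt{-\Delta})$ on $L^2(M)$. Let $\kcal(s,s')$ be the value at
$(\gamma(s),\gamma(s'))$ of $P$ in the even case, and of
$h^2\partial_{\nu_x}\partial_{\nu_y}P$ in the odd case.

\begin{lem}\label{KERNEL}
Uniformly for $|s-s'|\le\inj$ and $\mu\ge1$,
$$\kcal(s,s')=\frac{\hat\rho(0)}{2\pi}\,\mu\,B\big(\mu(s-s')\big)
+O_\rho(\mu^{1/2}).$$
\end{lem}

\begin{proof}
Let $r(x,y)$ be the distance on the universal cover, where $r^2$ is smooth. The
Hadamard parametrix \cite{Be,So} expresses the kernel of $\cos t\sqrt{-\Delta}$
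on the cover as
$$\sum_{l=0}^Lw_l(x,y)\int_0^\infty J_0(\tau r)\,
(\tau^{-1}\partial_\tau)^l(\cos t\tau)\,\tau\,d\tau+R(t,x,y).$$
Here the $w_l$ are smooth, $w_0(x,x)=1/2\pi$, and $R\in C^2$ if $L$ is large. (The
$l$th integral is the Fourier representation of a constant multiple of the usual
distribution $|t|(t^2-r^2)_+^{l-3/2}$.) We integrate against
$\hat p(t)/2\pi=\hat\rho(t)\cos(\mu t)/\pi$. Locally uniformly on the cover, the
kernel of $p(\sqrt{-\Delta})$ is then
\begin{equation}\label{HAD}
\sum_{l=0}^Lw_l(x,y)\int_0^\infty J_0(\tau r)\,p_l(\tau)\,\tau\,d\tau
+O_{C^2}(1),\qquad p_l=(\tau^{-1}\partial_\tau)^lp .
\end{equation}
As $p$ is even, $p_l$ is smooth, and
$p_l(\tau)=O(\mu^{-l}(1+|\tau-\mu|)^{-10})$ for $\tau\ge0$. We obtain $P$ by
summing over the deck translates of $y$. By finite propagation speed, only
$O_\rho(1)$ of them contribute.

Lift $\gamma(s),\gamma(s')$ to points $x,y$ at distance $|s-s'|$ on one lift of
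$\gamma$. For $i\le2$, the derivatives of $J_0(\tau r)$ of order $i$ in $(x,y)$
are $O((1+\tau)^i(1+\tau r)^{-1/2})$. So the terms of \eqref{HAD} with $l\ge1$,
and those in which a normal derivative falls on $w_0$, contribute $O(1)$ to
$\kcal$. The non-trivial translates have $r\ge\inj$ and contribute
$O(\mu^{1/2})$.

In the remaining term $r=|s-s'|$. Since $\gamma$ is a geodesic, we have
$\partial_{\nu_x}r^2=\partial_{\nu_y}r^2=0$ and
$\partial_{\nu_x}\partial_{\nu_y}r^2=-2+O(r)$. It follows that
$$\partial_{\nu_x}\partial_{\nu_y}J_0(\tau r)
=(1+O(r))\,\tau^2\,\frac{J_1(\tau r)}{\tau r}.$$
With $e=0$ in the even case and $e=2$ in the odd case, we get
$$\kcal(s,s')=\frac{1+O(r)}{2\pi}\int_0^\infty
B(\tau r)\,(\tau/\mu)^e\,p(\tau)\,\tau\,d\tau+O(\mu^{1/2}).$$
Now $|B(t)|+|B'(t)|\le C(1+|t|)^{-1/2}$. Dropping the term $O(r)$, and replacing
$\tau$ by $\mu$ except in $p$, therefore costs
$O(1+\mu r(1+\mu r)^{-1/2})=O(\mu^{1/2})$. Finally,
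$\int_0^\infty p\,d\tau=\hat\rho(0)$.
\end{proof}

\subsection{Mass near the zeros}

Because $J_0$ is not integrable, we first add two translates of $f$. Let $m$ be
a positive odd multiple of $\pi$. Put
$$v(s)=f\big(s+\tfrac{mh}2\big)+f\big(s-\tfrac{mh}2\big),$$
and for any function $F$ write $F^\sharp(t)=F(t-m)+2F(t)+F(t+m)$. The expansion
$J_0(t)=(2/\pi t)^{1/2}\cos(t-\pi/4)+O(t^{-3/2})$ shows that the leading terms
cancel in $J_0^\sharp$; a similar cancellation is noted in \cite[\S2]{Zenz}. Also
$J_1(t)/t=O(t^{-3/2})$. So $B^\sharp\in L^1(\R)$ for both parities.

Let $\kappa$ be as in Proposition \ref{CORR}, and expand $Q_\kappa(v)$ into four
terms. In two of them we translate $t$ by $\pm m$. In the other two we translate
$s$ by $\pm mh/2$, which changes $\chi$ by $O(h)$. By \eqref{SUP} and Lemma
\ref{LIMIT}, applied to $k^\sharp$, we have along the QE subsequence
$$Q_\kappa(v)=Q_{\kappa^\sharp}(f)+O(h\|f\|_\infty^2)
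\longrightarrow c_0\int\kappa B^\sharp\,dt .$$
As $m\to\infty$ the right side tends to $2c_0\int\kappa B\,dt<0$. Fix $m$ for
which it is negative.

Let $E$ be the set of points of $\beta$ within $(m+6)h$ of a zero of $f$ in
$\beta$, so that $|E|\le Cnh$. For small $h$, if the integrand of $Q_\kappa(v)$ is
negative at $(s,t)$, then $f$ vanishes within $(3+m/2)h$ of $s$, and both points
$s\pm ht/2$ lie in $E$. Put $w=v\,1_E$. By Cauchy--Schwarz, for small $h$,
\begin{equation}\label{LOWER}
\|w\|_2^2\ge-Q_\kappa(v)\ge c .
\end{equation}

\subsection{Completion of the proof of Theorem \ref{theo2}}

Given $\varepsilon>0$, choose $\rho\ge0$ as above with $\rho(0)=1$ and
$\hat\rho(0)=2\pi\varepsilon$; this is achieved by dilating one such function.
Complete $u$ to a real orthonormal eigenbasis $\{e_i\}$ of $L^2(M)$, with
eigenvalues $\mu_i^2$. Let $v_i$ be the image of $e_i$ under the linear map which
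produced $v$ from $u$, keeping the same $h$ and the same type of Cauchy data.
Adding four translates of Lemma \ref{KERNEL} gives, for $s,s'\in\beta$,
$$\sum_ip(\mu_i)\,v_i(s)v_i(s')
=\varepsilon\mu\,B^\sharp\big(\mu(s-s')\big)+O_\varepsilon(\mu^{1/2}).$$
We integrate against $w(s)w(s')$. Since $p\ge0$ and $p(\mu)\ge1$, Young's
inequality and the bound $\|w\|_1^2\le|E|\,\|w\|_2^2$ give
$$\|w\|_2^4=\langle v,w\rangle^2\le\sum_ip(\mu_i)\langle v_i,w\rangle^2
\le\Big(\varepsilon\|B^\sharp\|_1+C_\varepsilon\,\mu^{1/2}|E|\Big)\|w\|_2^2 .$$
Fix $\varepsilon$ with $\varepsilon\|B^\sharp\|_1\le c/2$, where $c$ is the
constant in \eqref{LOWER}. Then
$$c/2\le C_\varepsilon\,\mu^{1/2}|E|\le Cnh^{1/2}.$$
Thus $n\ge\frac c{2C}\lambda^{1/4}$, and Proposition \ref{EULER} finishes the
proof. \qed

\end{document}
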